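# The limits of $L^p$ theory for constant-coefficient elliptic operators on Lipschitz domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$ we construct a Lipschitz domain and a strongly elliptic scalar operator with constant complex coefficients for which the Dirichlet, regularity and Neumann problems fail in every $L^p$. The classical Dirichlet problem loses both existence and uniqueness. In the Besov scale, solvability can be confined to an arbitrarily small neighbourhood of the energy space. In the plane we give a necessary and sufficient condition for $L^p$ Dirichlet solvability, in terms of conformal welding. For real symmetric second-order systems we prove that Shen's exponent $2(d-1)/(d-3)$ is sharp for every $d\ge4$.

## 1. Introduction

### 1.1 Previous results

Flattening a Lipschitz graph turns a constant-coefficient operator into an operator $\operatorname{div}A\nabla$ in a half-space, with $A$ independent of the transverse variable $t$. For complex $t$-independent operators satisfying De Giorgi–Nash–Moser estimates, Hofmann, Mitrea and Morris [HMM] proved that the layer potentials are bounded in $L^p$ and endpoint spaces. Whether the boundary value problems are solvable is a separate question.

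*Real coefficients.* In the symmetric case the Dirichlet, regularity and Neumann problems are solvable in $L^2$ [D, JK, KP]. Without symmetry, the first two are solvable for some $p$ [KKPT, HKMP1, HKMP2] and in a region of Besov spaces [BM]. The Neumann problem is solvable for some $p$ in the plane [KR]. Mourgoglou [Mo] recently showed that it can fail for all $p$ when $d\ge3$. In his example the other two problems remain solvable.

*Complex coefficients.* Solvability is known for small perturbations of the solvable real cases [AAAHK, HMM, HKMP2], and under structural hypotheses such as Hermitian or block form [AAM]. To my knowledge, it was unknown whether a constant complex operator on a Lipschitz domain always admits some exponent $p$, even in the plane. Corners [VV] and thin cones [MNP1] each exclude only part of the range. For these operators Verchota and Vogel [VV] solved the classical Dirichlet problem in piecewise $C^1$ planar Lipschitz domains. More general domains remained open; see [BFM, §1].

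*Real symmetric constant-coefficient systems.* On bounded Lipschitz domains the Dirichlet problem is uniquely solvable in $L^2$ [DKV, G]. For $d=3$ it is solvable for $2\le p\le\infty$ [DK]. For $d\ge4$, Shen [S1] proved solvability for
$$2-\varepsilon<p<\frac{2(d-1)}{d-3}+\varepsilon .$$
The upper exponent was known to be sharp for equations of order $2m\ge4$ with $d\le2m+1$ [PV, S2]. I know of no earlier proof of sharpness for second-order systems.

### 1.2 Definitions

Let $G\subset\mathbb R^d$ be a bounded Lipschitz domain or a Lipschitz graph domain. Put $\delta=\operatorname{dist}(\cdot,\partial G)$ and
$$Nu(P)=\sup\{|u(X)|:X\in G,\ |X-P|<30\,\delta(X)\}.$$
The choice of aperture is immaterial. We write $B^s_p=B^s_{p,p}$.

*Test data* are compactly supported Lipschitz Dirichlet data $f$, or bounded, compactly supported, mean-zero Neumann data $g$. The Lax–Milgram lemma gives an *energy solution* $u$, with $\nabla u\in L^2(G)$. As usual, a problem is *solvable* if the corresponding estimate holds for all test data:

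- $(D)_p$, $1<p\le\infty$: $\|Nu\|_p\le C\|f\|_p$.
- $(R)_p$ and $(N)_p$, $1\le p<\infty$: $\|N(\nabla u)\|_p\le C\|\nabla_{\tan}f\|_p$, respectively $C\|g\|_p$. For $p=1$ the data carry the Hardy space norm.
- $(D)_{s,p}$ and $(N)_{s,p}$, $0<s<1$, $1\le p\le\infty$: $\|\delta^{1-s-1/p}\nabla u\|_{L^p(G)}\le C\|f\|_{\dot B^s_p}$, respectively $C\|g\,d\sigma\|_{\dot B^{s-1}_p}$.

Thus $(D)_\infty$ is the weak maximum principle and $(D)_{s,\infty}$ is the Hölder problem. The point $(s,1/p)=(\frac12,\frac12)$ is the energy estimate, which always holds.

### 1.3 New results

Write $X=(x,t,y)\in\mathbb R\times\mathbb R\times\mathbb R^{d-2}$. For $0\le\theta<\pi/2$ let
$$L_\theta=e^{i\theta}\partial_x^2+e^{-i\theta}\partial_t^2+\Delta_y .$$
Its diagonal coefficient matrix $A_\theta$ satisfies $\operatorname{Re}(A_\theta\xi\cdot\bar\xi)\ge\cos\theta\,|\xi|^2$. Given $\varphi:\mathbb R\to\mathbb R$, put
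$$\Omega=\{t>\varphi(x)\},\qquad Q_0=(-4,4)\times(-5,5)\times(0,\pi)^{d-2},\qquad \Omega_0=\Omega\cap Q_0 .$$

**Theorem 1.** There are a 1-Lipschitz function $\varphi$ with $\varphi(0)=0$ and a number $\theta_0<\pi/2$ with the following properties. Let $d\ge2$, and let $G=\Omega$ or $G=\Omega_0$.

(a) If $\theta_0<\theta<\pi/2$, none of $(D)_p$, $(R)_p$, $(N)_p$ is solvable for $L_\theta$ in $G$, for any $p$.

(b) Let $\varepsilon>0$. For all $\theta$ sufficiently close to $\pi/2$, both $(D)_{s,p}$ and $(N)_{s,p}$ fail whenever $|s-\frac12|+|\frac1p-\frac12|\ge\varepsilon$.

The next theorem does not refer to energy solutions.

**Theorem 2.** Let $G$ and $\theta$ be as in Theorem 1(a).

(a) There is a nonzero solution of $L_\theta u=0$ that is locally Hölder continuous on $\overline G$, vanishes on $\partial G$, and is $O((1+|X|)^{-d})$. In particular, $Nu\in L^p$ for all $1\le p\le\infty$.

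(b) Some bounded continuous function on $\partial G$ is not the trace of any bounded solution in $C(\overline G)$. For each $1<p<\infty$, some $f\in L^p(\partial G)$ is not the nontangential limit of any solution with $Nu\in L^p$.

After flattening $\Omega$, the coefficients are $t$-independent, and solutions of the equation and its adjoint satisfy interior Lipschitz estimates. So the standard assumptions of [HMM] hold with the best possible exponent, and yet no $L^p$ problem is solvable. Since the double layer potential is bounded, Theorem 2(b) also shows that its boundary operator $-\frac12I+K$ is not onto $L^p$ for any $1<p<\infty$.

In Section 2 we attach to every planar operator and Lipschitz graph a parametrized quasiline $\gamma:\mathbb R\to\mathbb C$, the *welding curve*. It decides Dirichlet solvability.

**Theorem 3.** Let $L$ be a strongly elliptic scalar operator with constant complex coefficients in a planar Lipschitz graph domain, and let $1<p<\infty$. Then $(D)_p$ is solvable if and only if $\gamma$ is locally absolutely continuous and
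$$\Big(\frac1{|I|}\int_I|\gamma'|^{p'}\Big)^{1/p'}\le C\,\Big|\frac1{|I|}\int_I\gamma'\Big|\quad\text{for all bounded intervals }I. \tag{1.1}$$
Moreover, the following are equivalent: $(D)_p$ is solvable for some finite $p$; $(D)_\infty$ is solvable; $\gamma(\mathbb R)$ is a chord-arc curve.

Finally, we determine how much symmetry restores.

**Theorem 4.** Let $d\ge4$ and $p>2(d-1)/(d-3)$. There are a real symmetric constant-coefficient second-order system satisfying the Legendre condition, a bounded Lipschitz domain in $\mathbb R^d$, and an energy solution $u$ with Lipschitz boundary values such that $Nu\notin L^p$. In particular, the weak maximum principle fails. For $d=4,5$ one can take a Lamé system $\mu\Delta+(\lambda+\mu)\nabla\operatorname{div}$ with $\mu>0$ and $\lambda+2\mu>0$.

Each $p<2$ already fails for the Laplacian in some Lipschitz domain. Hence the exponents valid for all symmetric systems and all bounded Lipschitz domains are exactly $2\le p\le 2(d-1)/(d-3)$. Our Lamé parameters have $\lambda+\mu<0$. We do not settle the physical range of parameters or the Stokes system.

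The idea behind Theorems 1 and 2 is that $L_\theta$ degenerates to a wave operator in $(x,t)$ as $\theta\to\pi/2$. The welding curve then approaches the curve whose welding homeomorphism is $x-\varphi(x)\mapsto x+\varphi(x)$, and this can be any increasing bi-Lipschitz map. For Theorem 4 we obtain the polyharmonic equation as a limit of second-order systems, and transfer its singularity by subharmonicity in the limiting parameter.

### 1.4 Results used

**(Q1) Quasiconformal maps** [AIM]. If $\|\mu\|_\infty<1$, the equation $\bar\partial W=\mu\,\partial W$ has a unique quasiconformal solution $W:\mathbb C\to\mathbb C$ fixing $0$ and $1$. Every continuous $W^{1,2}_{\rm loc}$ solution on an open set is $\Phi\circ W$ with $\Phi$ holomorphic. Normalized $K$-quasiconformal maps are uniformly quasisymmetric, locally $1/K$-Hölder, and uniformly bounded in $W^{1,q}_{\rm loc}$ for some $q(K)>2$. For fixed $K$, almost everywhere convergence of the coefficients $\mu$ implies locally uniform convergence of the maps.

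**(Q2) Bishop's theorem** [Bi], which followed an example of Semmes [Se]. For every $\Delta<2$ there is a quasicircle of Hausdorff dimension greater than $\Delta$ whose two harmonic measures satisfy $C^{-1}\omega_+\le\omega_-\le C\omega_+$. Equivalently, its welding homeomorphism is bi-Lipschitz.

**(Q3) Besov spaces** [T, MR]. Let $0<s<1$ and $1\le p\le\infty$. If $r^{1-s-1/p}\nabla w(x,r)\in L^p$ near an interval of $\{r=0\}$, the trace of $w$ is locally in $B^s_p$. A distribution that is bounded on test functions in the $B^s_p$ norm belongs to $B^{-s}_{p'}$. If $s>1/p$, then $B^s_p(\mathbb R)\subset C^{s-1/p}$.

**(Q4) Meyers' estimate**, a consequence of Lax–Milgram and Šneĭberg's theorem [Sn]. Let $G$ be a planar domain as in §1.2. Let $\kappa>0$, or $\kappa\ge0$ if $G$ is bounded. Then $L-\kappa:W^{1,q}_0(G)\to W^{-1,q}(G)$ is an isomorphism for $q$ near $2$.

## 2. The welding curve

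Let $L=\operatorname{div}A\nabla$ in the $(x,t)$-plane, where $A$ is constant, complex and symmetric, and $\operatorname{Re}A>0$. A constant antisymmetric part would not affect the equation.

The polynomial $A_{11}+2A_{12}\tau+A_{22}\tau^2$ has no real roots. Deforming $A$ to the identity shows that its roots $\tau_\pm$ satisfy $\pm\operatorname{Im}\tau_\pm>0$. Put $z_\pm=x+\tau_\pm t$. Holomorphic functions of $z_+$ or of $z_-$ solve $Lu=0$. With $\nabla^\perp=(\partial_t,-\partial_x)$ and $c_A=\frac12A_{22}(\tau_+-\tau_-)\ne0$, we have
$$A\nabla z_\pm=\mp c_A\nabla^\perp z_\pm. \tag{2.1}$$
The vectors $\nabla z_\pm$ are linearly independent. So if $v_\pm$ is holomorphic in $z_\pm$, then for either choice of sign on the right,
$$|\nabla v_+|+|\nabla v_-|\le C|\nabla(v_+\pm v_-)|. \tag{2.2}$$

Let $\varphi$ be Lipschitz. A *matched pair* over an open interval $J$ is a pair of continuous functions $v_\pm$ on $\{x\in J,\ t\ge\varphi(x)\}$ that are

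- holomorphic in $z_\pm$ above the graph,
- locally in $W^{1,2}$ up to the graph, and
- equal on the graph.

Its *trace* is $x\mapsto v_\pm(x,\varphi(x))$.

Unfold a pair by setting $\tilde v(x\pm ir)=v_\pm(x,\varphi(x)+r)$ for $r>0$. The unfolding $Z$ of $(z_+,z_-)$ may jump across $\mathbb R$, but on each half-plane it is bi-Lipschitz with Jacobian $|\operatorname{Im}\tau_\pm|>0$. Thus $\mu=\bar\partial Z/\partial Z$ satisfies $\|\mu\|_\infty<1$, with a bound depending only on $A$ and $\|\varphi'\|_\infty$. On each half-plane, $\mu$ is a continuous function of $\varphi'(x)$. Matched pairs over $J$ correspond exactly to continuous $W^{1,2}_{\rm loc}$ solutions of $\bar\partial\tilde v=\mu\,\partial\tilde v$ in $J+i\mathbb R$.

Let $W$ be the normalized solution from (Q1). Define
$$w_\pm(x,\varphi(x)+r)=W(x\pm ir),\qquad \gamma=W|_{\mathbb R},\qquad U=w_+-w_-,\qquad V=w_++w_- .$$
The functions $U$ and $V$ solve $Lu=0$ and lie in $W^{1,q}$ on bounded sets, for some $q>2$. Their traces are $0$ and $2\gamma$.

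**Lemma 2.1.**

(i) Every matched pair over $J$ is $\Phi(w_\pm)$, with $\Phi$ holomorphic on $W(J+i\mathbb R)$. Its trace is therefore $\Phi\circ\gamma$.

(ii) Let $\psi$ be Lipschitz with compact support, and write $\psi^\flat(x)=\psi(x,\varphi(x))$. Then
$$\int_{t>\varphi}A\nabla U\cdot\nabla\psi=2c_A\int\gamma\,\partial_x\psi^\flat\,dx,\qquad \int_{t>\varphi}A\nabla V\cdot\nabla\psi=0 .$$

(iii) If $\varphi$ is smooth, so is $\gamma$.

*Proof.* Part (i) is (Q1). For (ii), equation (2.1) gives $A\nabla U=-c_A\nabla^\perp V$ and $A\nabla V=-c_A\nabla^\perp U$. Now use Stokes' formula $\int\nabla^\perp v\cdot\nabla\psi=-\int v^\flat\,\partial_x\psi^\flat\,dx$. For (iii), $U$ is a $W^{1,2}_{\rm loc}$ solution with zero trace, so it is smooth up to a smooth boundary. The components of $\nabla w_\pm$ are constant linear combinations of those of $\nabla U$. ∎

## 3. Solvability forces regularity of the welding curve

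Now let $d\ge2$. Replace $A$ by $A\oplus I$, and regard $U,V$ as functions independent of $y$. Say that $G$ is in *standard position* if
$$G\cap Q_0=\{t>\varphi(x)\}\cap Q_0,$$
where $\varphi$ is 1-Lipschitz and $\varphi(0)=0$.

**Proposition 3.1.** Let $G$ be in standard position.

(i) If $(D)_p$ is solvable, then $|\int\gamma a'\,dx|\le C\|a\|_p$ for all $a\in C_c^\infty(-2,2)$. Here $C$ depends only on $A,d,p$ and the solvability constant.

(ii) If $(R)_p$ or $(N)_p$ is solvable, then $\gamma$ has bounded variation on $[-2,2]$.

(iii) If $(D)_{s,p}$ or $(N)_{s,p}$ is solvable, then $\gamma\in B^s_p\cap B^{1-s}_{p'}$ locally in $(-2,2)$.

*Proof.* Let $Q=(-3,3)\times(-4,4)\times(\frac12,\frac52)^{d-2}$. Fix $\eta\in C_c^\infty(Q)$ equal to $1$ near $[-2,2]^2\times[1,2]^{d-2}$. Write $\mathcal B(u,v)=\int_GA\nabla u\cdot\nabla v$, and let $\partial_\nu$ be the outward conormal derivative.

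For $Y\in\{U,V\}$ put
$$k_Y=L(\eta Y)=2A\nabla\eta\cdot\nabla Y+YL\eta\quad\text{in }G.$$
By (Q1), $k_Y$ is bounded in $L^\infty_yL^q_{x,t}$, uniformly in $\varphi$. Integration by parts gives, for $\psi\in W^{1,2}(Q\cap G)$,
$$\mathcal B(\eta Y,\psi)=\mathcal B(Y,\eta\psi)+\int_{\partial G}Y\psi\,\partial_\nu\eta\,d\sigma-\int_Gk_Y\psi. \tag{3.1}$$

Let $\|u\|_*$ denote the norm of $L^1_yL^2_{x,t}(Q\cap G)$. Then
$$\Big|\int_Gk_Yu\Big|\lesssim\|u\|_*,\qquad \|u\|_*\lesssim\|u\|_{W^{1,1}(Q\cap G)},\qquad \|u\|_*\lesssim\|Nu\|_p . \tag{3.2}$$
The second inequality is the planar Sobolev inequality on each slice. For the third, put $m(y)=\int_{-4}^4Nu(x,y)\,dx$, in graph coordinates. In $Q\cap G$,
$$|u(x,\varphi(x)+r,y)|\lesssim\min\{Nu(x,y),\,m(y)/r\}.$$
Squaring and integrating in $r$ and $x$ gives $\|u(\cdot,\cdot,y)\|_2\lesssim m(y)$. Now integrate in $y$.

*Step 1: testing against $U$ and $V$.* Fix $b\in C_c^\infty((1,2)^{d-2})$ with integral $1$; when $d=2$, take $b=1$. Let $a\in C_c^\infty(-2,2)$.

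Let $u$ be the energy solution with Dirichlet datum $a(x)b(y)$ on the graph in $Q_0$ and $0$ elsewhere. Since $\eta U$ has zero trace, $\mathcal B(\eta U,u)=0$. Since $LU=0$, the number $\mathcal B(U,\eta u)$ depends only on the trace of $\eta u$. So (3.1) and Lemma 2.1(ii) give
$$2c_A\int\gamma a'\,dx=\int_Gk_Uu. \tag{3.3}$$
Together with (3.2), this proves (i).

If instead $u$ is the energy solution with Neumann datum $g\,d\sigma=a'(x)b(y)\,dx\,dy$, then (3.1) gives
$$2\int\gamma a'\,dx=\int_{\partial G}Vu\,\partial_\nu\eta\,d\sigma-\int_Gk_Vu. \tag{3.4}$$
In this case normalize $u$ to have mean zero on $Q\cap G$.

Assume $(D)_{s,p}$ or $(N)_{s,p}$. The corresponding datum has norm $\lesssim\|a\|_{B^s_p}$. Since $s>0$, Hölder's inequality gives
$$\|\nabla u\|_{L^1(Q\cap G)}\lesssim\|\delta^{1-s-1/p}\nabla u\|_p\lesssim\|a\|_{B^s_p}.$$
Poincaré's inequality, using the boundary values in the Dirichlet case, bounds $\|u\|_{W^{1,1}(Q\cap G)}$ in the same way. By (3.2)–(3.4) and the $W^{1,1}$ trace inequality,
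$$\Big|\int\gamma a'\,dx\Big|\lesssim\|a\|_{B^s_p}.$$
By (Q3), $\gamma\in B^{1-s}_{p'}$ locally.

*Step 2: realizing $U$ and $V$ as parts of energy solutions.* Extend $k_Y$ by zero. Add a smooth function compactly supported outside $\overline G$, so that the sum $k$ has vanishing moments of orders $0$ and $1$. Let $F=-E*k$, where $E$ is the fundamental solution of $L$. We have
$$\int|\nabla E(x,t,y)|\,dy\lesssim|(x,t)|^{-1}\in L^{q'}_{\rm loc}(\mathbb R^2).$$
Hence $F\in C^1(\mathbb R^d)$. The moment conditions give $|F|+|\nabla F|\lesssim(1+|X|)^{-d}$.

The function $u=\eta Y+F$ is a finite-energy solution in $G$. For $Y=U$ its Dirichlet datum is $F$. For $Y=V$, (3.1) shows that its Neumann datum is $V\partial_\nu\eta+\partial_\nu F$. This datum is $O((1+|X|)^{-d})$ and has mean zero.

If $G$ is bounded, these are test data. If $G$ is unbounded, a dyadic decomposition writes each as a sum of test data supported in $\{|X|\le2^j\}$, of size $O(2^{-jd})$ in the Lipschitz or the supremum norm respectively. This series converges absolutely in every data norm of §1.2, including the energy norm. So in both cases any assumed solvability estimate applies to $u$.

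Under $(R)_p$ or $(N)_p$ we obtain $N(\nabla u)\in L^1_{\rm loc}$. By (2.2) and the boundedness of $\nabla F$, the functions $x\mapsto w_+(x,\varphi(x)+r)$ have uniformly bounded variation on $[-2,2]$ for small $r$. Letting $r\to0$ proves (ii).

Under $(D)_{s,p}$ or $(N)_{s,p}$, the same reasoning and $s<1$ give $\delta^{1-s-1/p}\nabla w_+\in L^p$ near the graph over $[-2,2]$. By (Q3), $\gamma\in B^s_p$ locally. With Step 1, this proves (iii). ∎

## 4. The domain and the proof of Theorem 1

For $L_\theta$ we have $z_\pm=x\pm\tau t$, where $\tau=ie^{i\theta}$. Note that $\tau\to-1$ as $\theta\to\pi/2$.

**Lemma 4.1.** For each integer $j\ge1$ there are a 1-Lipschitz function $\varphi_j$ with $\varphi_j(0)=0$ and an exponent $\alpha_j\in(0,1)$ with the following property. For all $\theta$ sufficiently close to $\pi/2$, there is a matched pair for $\varphi_j$ over $\mathbb R$ whose trace $\gamma_j$ satisfies
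$$\gamma_j\in C^{\alpha_j}[-1,1],\qquad \dim\gamma_j([-1,1])>2-1/j .$$

*Proof.* Take a curve from (Q2) of dimension greater than $2-1/j$, and send one of its points to infinity. Let $f_\pm$ be conformal maps of the half-planes $\mathbb H_\pm$ onto its two sides, fixing $\infty$. Then $f_+=f_-\circ h$ on $\mathbb R$, with $h$ increasing and bi-Lipschitz for the chordal metric. Since $h$ fixes $\infty$, we have $1+h(\xi)^2\approx1+\xi^2$. So $h$ is also bi-Lipschitz for the Euclidean metric.

Define $\varphi_j$ parametrically by
$$x=\tfrac12(h(\xi)+\xi),\qquad \varphi_j(x)=\tfrac12(h(\xi)-\xi).$$
It is 1-Lipschitz. The maps $\xi_\pm(x)=x\mp\varphi_j(x)$ are increasing and bi-Lipschitz, and $\xi_-=h\circ\xi_+$. Thus
$$\gamma^0:=f_+\circ\xi_+=f_-\circ\xi_- .$$
This map does not depend on $\theta$. It is locally Hölder, because $f_+$ extends quasiconformally to the plane. Choose a compact interval $I$ with $\dim\gamma^0(I)>2-1/j$.

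Define
$$T_\pm(\xi+ir)=\xi+ir\pm(1+\tau)\,\varphi_j(\xi_\pm^{-1}(\xi)).$$
For $\theta$ near $\pi/2$ these are orientation-preserving bi-Lipschitz maps of $\mathbb C$, with constants tending to $1$. They satisfy
$$T_\pm(\xi_\pm(x))=x\pm\tau\varphi_j(x)=z_\pm(x,\varphi_j(x)).$$
Since $z_+$ preserves orientation and $z_-$ reverses it, $T_\pm$ maps $\mathbb H_\pm$ onto $z_\pm(\{t>\varphi_j\})$.

Let $\Psi$ be a quasiconformal map of $\mathbb C$ whose Beltrami coefficient on $f_\pm(\mathbb H_\pm)$ equals that of $T_\pm\circ f_\pm^{-1}$. Its dilatation $K_\theta$ tends to $1$. The functions
$$v_\pm=\Psi\circ f_\pm\circ T_\pm^{-1}\circ z_\pm$$
are holomorphic and injective in $z_\pm$, and continuous up to the graph. By the area formula they have finite energy on bounded sets. Both have trace $\gamma_j=\Psi\circ\gamma^0$, so they form a matched pair.

The maps $\Psi$ and $\Psi^{-1}$ are locally $1/K_\theta$-Hölder. Hence, for $\theta$ near $\pi/2$, the trace $\gamma_j$ is Hölder with an exponent independent of $\theta$, and
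$$\dim\gamma_j(I)\ge K_\theta^{-1}\dim\gamma^0(I)>2-1/j .$$
A translation and a dilation of the $(x,t)$-plane give the stated normalization. ∎

**Lemma 4.2.** For $\varphi(x)=|x|$ there is a matched pair with trace $\operatorname{sgn}(x)|x|^{\lambda_\theta}$, where $\operatorname{Re}\lambda_\theta>0$ and $\lambda_\theta\to0$ as $\theta\to\pi/2$.

*Proof.* Put $\rho=\tan(\theta/2+\pi/4)$, so that $(\tau-1)/(\tau+1)=i\rho$. The maps $z_\pm/(1\pm\tau)$ send $\{t>|x|\}$ onto the first and fourth quadrants respectively. They equal $|x|$ on the right boundary ray and $|x|(i\rho)^{\pm1}$ on the left one. Take the principal powers
$$v_\pm=\Big(\frac{z_\pm}{1\pm\tau}\Big)^{\lambda_\theta},\qquad \lambda_\theta=\frac{i\pi}{\log\rho+i\pi/2}.$$
Both have the stated trace. They have locally finite energy because $\operatorname{Re}\lambda_\theta>0$. Finally, $\rho\to\infty$ as $\theta\to\pi/2$. ∎

**Lemma 4.3.** Let $I$ be a compact interval, $p<\infty$, and $s,\alpha,\varepsilon\in(0,1)$. If $\beta\in C^\alpha(I)\cap B^s_p(I)$ and $s-1/p\ge-\varepsilon\alpha$, then $\dim\beta(I)\le p/(1-\varepsilon)$.

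*Proof.* Put $P=p/(1-\varepsilon)$ and $S=(1-\varepsilon)s+\varepsilon\alpha$. Then $S-1/P\ge\varepsilon^2\alpha>0$, and
$$\iint_{I\times I}\frac{|\beta(x)-\beta(x')|^P}{|x-x'|^{1+SP}}\le[\beta]_{C^\alpha}^{\varepsilon P}\iint_{I\times I}\frac{|\beta(x)-\beta(x')|^p}{|x-x'|^{1+sp}}<\infty .$$
Partition $I$ into intervals $J$ of length $r$. Morrey's inequality on each $J$ gives $\sum_J(\operatorname{diam}\beta(J))^P\lesssim r^{SP-1}$, which tends to $0$ with $r$. ∎

**The domain.** Let $\varphi^{(n)}$ be the mollification of $\varphi_1$ at scale $1/n$, shifted by a constant so that $\varphi^{(n)}(0)=0$. List all the functions $\varphi_j$ and $\varphi^{(n)}$ in a single sequence $(\psi_l)$. Choose disjoint intervals $J_l=(x_l-4r_l,x_l+4r_l)\subset(1,2)$. Define $\varphi$ by $\varphi(0)=0$ and
$$\varphi'(x)=\begin{cases}\operatorname{sgn}x,&|x|<1,\\ \psi_l'((x-x_l)/r_l),&x\in J_l,\\ 0,&\text{otherwise}.\end{cases}$$
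This function is 1-Lipschitz and does not depend on $\theta$ or $d$. Both $\Omega$ and $\Omega_0$ are in standard position.

**Proof of Theorem 1.** Let $\gamma$ be the welding curve of $\varphi$ and $L_\theta$. Translations and dilations preserve matched pairs. So, by Lemma 2.1(i), each trace $\gamma_j|_{[-1,1]}$ is, after an affine change of variable, a Lipschitz function of $\gamma$ restricted to a compact subinterval of $(-2,2)$. The same holds for the trace in Lemma 4.2 near $0$. These traces therefore inherit bounded variation and Besov regularity of order less than $1$ from $\gamma$.

(a) Choose $\theta_0$ so that Lemma 4.1 applies with $j=1$ for all $\theta>\theta_0$. Then $\gamma([-2,2])$ has dimension greater than $1$, so $\gamma$ has unbounded variation on $(-2,2)$. Parts (i) and (ii) of Proposition 3.1 exclude all the problems in (a).

(b) Fix $\varepsilon\in(0,1)$ and $j>1/\varepsilon$. Take $\theta$ so close to $\pi/2$ that Lemma 4.1 applies to $\varphi_j$ and $\operatorname{Re}\lambda_\theta<\varepsilon\alpha_j$. Suppose that $(D)_{s,p}$ or $(N)_{s,p}$ is solvable. By Proposition 3.1(iii), both model traces lie in $B^s_p\cap B^{1-s}_{p'}$.

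Put $\sigma=s-1/p$, and note that $(1-s)-1/p'=-\sigma$. If $\sigma\ne0$, then (Q3) shows that $\operatorname{sgn}(x)|x|^{\lambda_\theta}$ is $|\sigma|$-Hölder near $0$. Hence
$$|s-1/p|\le\operatorname{Re}\lambda_\theta<\varepsilon\alpha_j .$$
Now apply Lemma 4.3 to $\gamma_j$, using whichever of $(s,p)$ and $(1-s,p')$ has exponent at most $2$. This gives
$$\min(p,p')\ge(1-\varepsilon)(2-\varepsilon).$$
The last two inequalities place $(s,1/p)$ within $O(\varepsilon)$ of $(\frac12,\frac12)$. Since $\varepsilon$ was arbitrary, (b) follows. ∎

## 5. Proof of Theorem 2

**(a) Non-uniqueness.** The compact set $\Gamma_1=\gamma([-2,2])$ has dimension greater than $1$. By Frostman's lemma it carries a probability measure $\nu$ with $\nu(B(w,r))\lesssim r^{1+\beta}$ for some $\beta\in(0,1)$. The Cauchy transform
$$\mathcal C\nu(w)=\int\frac{d\nu(\zeta)}{w-\zeta}$$
is then $\beta$-Hölder on $\mathbb C$. This is the classical construction of non-removable sets for Hölder analytic functions; see [Ga]. The transform is holomorphic off $\Gamma_1$ and asymptotic to $1/w$ at infinity.

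For an integer $l\ge1$, put $\Phi=(\mathcal C\nu)^l$ and
$$u_*=\Phi(w_+)-\Phi(w_-).$$
This function solves the planar equation, is locally Hölder up to the graph, and vanishes on the graph.

We claim that $u_*$ is not in $W^{1,2}$ near the graph over $[-2,2]$. If it were, then by (2.2) the functions $\Phi(w_\pm)$ would form a matched pair over $\mathbb R$. By Lemma 2.1(i), $\Phi$ would be entire. This is impossible, since $\Phi\sim w^{-l}$ at infinity. In particular, $u_*\ne0$.

By quasisymmetry, $|W(\zeta)|\gtrsim|\zeta|^c$ at infinity for some $c>0$. Taking $l$ large therefore proves (a) for $G=\Omega$ and $d=2$.

In the other cases, let $G_2$ be the planar factor of $G$, and let $L$ be the planar part of $L_\theta$. Let $\eta$ be the cutoff of Section 3 for $d=2$. The distribution
$$(L-\kappa)(\eta u_*)=2\operatorname{div}(u_*A\nabla\eta)-u_*L\eta-\kappa\eta u_*$$
has bounded support and lies in $W^{-1,q}(G_2)$. By (Q4) it equals $(L-\kappa)v_\kappa$ for some $v_\kappa\in W^{1,q}_0(G_2)$ with $q>2$. The function
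$$u_\kappa=\eta u_*-v_\kappa$$
is Hölder continuous, vanishes on $\partial G_2$, and satisfies $Lu_\kappa=\kappa u_\kappa$. It is nonzero by the claim above.

For $G=\Omega_0$, take $u=u_{d-2}(x,t)\prod_{i=1}^{d-2}\sin y_i$.

Finally, let $G=\Omega$ and $d\ge3$. The isomorphism in (Q4) at $\kappa=1$ persists for $\kappa$ near $1$. It also persists after conjugation by $\omega=\exp(c\sqrt{1+x^2+t^2})$ for small $c>0$, since this changes the operator by $O(c)$ in norm. Hence $\kappa\mapsto\omega v_\kappa\in W^{1,q}_0$ is smooth near $\kappa=1$. Take a nonzero $\chi\in C_c^\infty(\mathbb R^{d-2})$ supported near the unit sphere, and put
$$u(x,t,y)=\int u_{|\xi|^2}(x,t)\,e^{iy\cdot\xi}\chi(\xi)\,d\xi .$$
This is a Hölder continuous solution that vanishes on $\partial\Omega$. It decays exponentially in $(x,t)$ and rapidly in $y$. It is nonzero by Fourier inversion.

**(b) Non-existence.** For $p<\infty$, consider the Banach space of solutions with $Nu\in L^p$ that have nontangential limits almost everywhere. For $p=\infty$, consider the Banach space of bounded solutions in $C(\overline G)$. Suppose that the trace map is onto $L^p(\partial G)$, respectively onto the bounded continuous functions. By the open mapping theorem, every datum $f$ then has some solution with
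$$\|Nu\|_p\le C_0\|f\|_p .$$
This statement is invariant under translations and dilations of $G$.

Translate and dilate $G$ so that it is in standard position with boundary function $\varphi^{(n)}$. Let $\gamma^{(n)}$ and $U^{(n)}$ be the objects of Section 2 for $\varphi^{(n)}$. Take a solution $u$ as above with datum $a(x)b(y)$, and put $u_r(x,t,y)=u(x,t+r,y)$. For small $r>0$, $u_r$ is a smooth solution near $\overline{Q\cap G}$. Since $\gamma^{(n)}$ is smooth, (3.1) and Lemma 2.1(ii) give
$$-2c_A\iint(\gamma^{(n)})'\,(\eta u_r)^\flat\,dx\,dy=\int_Gk_{U^{(n)}}u_r .$$
Let $r\to0$, using dominated convergence on the left and (3.2) on the right. We obtain
$$\Big|\int\gamma^{(n)}a'\,dx\Big|\le C\|a\|_\infty\qquad(a\in C_c^\infty(-2,2)),$$
with $C$ independent of $n$.

Since $(\varphi^{(n)})'\to\varphi_1'$ almost everywhere, (Q1) shows that $\gamma^{(n)}$ converges locally uniformly to the welding curve of $\varphi_1$. That curve therefore has bounded variation on $(-2,2)$. This contradicts Lemmas 2.1(i) and 4.1. ∎

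## 6. Proof of Theorem 3

Stretching the variable $t$ changes the constant matrix $A$ but not $\gamma$. So we may assume that $\varphi$ is 1-Lipschitz.

*Necessity.* Translations and dilations of the domain preserve the solvability constant. They change $\gamma$ only by affine maps of its source and target. We may therefore assume that $I=[0,1]$ and $\varphi(0)=0$, so that $\gamma(1)-\gamma(0)=1$. For finite $p$, Proposition 3.1(i) gives $\|\gamma'\|_{L^{p'}(I)}\le C$, which is (1.1). For $p=\infty$ it bounds the length of $\gamma(I)$ by $C$, which is the chord-arc condition.

*Sufficiency.* Assume (1.1). Then $\Gamma=\gamma(\mathbb R)$ is chord-arc. Let $F$ be a compactly supported Lipschitz extension of a test datum $f$. Extend $w_+$ quasiconformally to the plane by the formula $W(x+i(t-\varphi(x)))$, and put $H=F\circ w_+^{-1}$. Then $H\in W^{1,q}(\mathbb C)$ for some $q>2$, and $H$ has compact support. With $\Omega_+=W(\mathbb H_+)$, Pompeiu's formula gives
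$$\Phi(w):=\frac1{2\pi i}\int_\Gamma\frac{H(\zeta)\,d\zeta}{\zeta-w}=1_{\Omega_+}H-\frac1{\pi w}*\big(1_{\Omega_+}\bar\partial H\big).$$
The last term is continuous on $\mathbb C$ and has gradient in $L^2$. Hence $\Phi$ has finite Dirichlet integral off $\Gamma$ and jumps by $H$ across $\Gamma$. It follows that $u=\Phi(w_+)-\Phi(w_-)$ is the energy solution with datum $f$. Explicitly,
$$u(X)=\frac1{2\pi i}\int_{\mathbb R}\frac{(w_+(X)-w_-(X))\,\gamma'(x)}{(\gamma(x)-w_+(X))(\gamma(x)-w_-(X))}\,f(x)\,dx .$$

Let $X=(x_0,\varphi(x_0)+r)$. For $j\ge0$ put $I_j=(x_0-2^jr,x_0+2^jr)$ and $\ell_j=|\int_{I_j}\gamma'|$, and let $I_{-1}=\emptyset$. Quasisymmetry of $W$ gives
$$|w_+(X)-w_-(X)|\approx\ell_0\lesssim2^{-cj}\ell_j,\qquad |\gamma-w_\pm(X)|\approx\ell_j\ \text{ on }I_j\setminus I_{j-1}.$$
Since $\ell_j\approx\int_{I_j}|\gamma'|$, we obtain
$$|u(X)|\lesssim\sum_{j\ge0}2^{-cj}\,\frac{\int_{I_j}|f||\gamma'|}{\int_{I_j}|\gamma'|}. \tag{6.1}$$
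This proves $(D)_\infty$. By (1.1) and Gehring's lemma, $|\gamma'|$ satisfies a reverse Hölder inequality with exponent $p_1'$ for some $1<p_1<p$. So (6.1) gives $Nu\lesssim(M|f|^{p_1})^{1/p_1}$, where $M$ is the Hardy–Littlewood maximal operator. This proves $(D)_p$.

Finally, suppose that $\Gamma$ is chord-arc. Then $w_+$, as a function of $z_+$, is a conformal map between two chord-arc domains. By Lavrentiev's theorem, harmonic measure and arclength are $A_\infty$-equivalent in such domains [GM, Ch. VII]. Hence $\gamma$ is locally absolutely continuous and $|\gamma'|\in A_\infty$. Together with the chord-arc condition, this gives (1.1) for some finite $p$. ∎

## 7. Symmetric systems: proof of Theorem 4

This section is independent of Sections 2–6. Let $d\ge4$, $m=\lfloor d/2\rfloor$ and $k=m-1$. Write $X=(X',X_d)$, and put
$$\mathcal K_M=\{X_d>-M|X'|\},\qquad \Sigma_M=\mathcal K_M\cap S^{d-1},\qquad \lambda_0=m-\tfrac{d-1}2 .$$

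### 7.1 A polyharmonic singularity

The following singularity is due to Maz'ya, Nazarov and Plamenevskiĭ [MNP2]; see also [PV]. We include a proof.

**Lemma 7.1.** For every $\rho>0$ there are $M>0$, a complex number $\lambda$ with $|\lambda-\lambda_0|\le\rho$, and a nonzero $\Phi\in W^{m,2}_0(\Sigma_M)$ such that $\phi=|X|^\lambda\Phi(X/|X|)$ satisfies $\Delta^m\phi=0$ in $\mathcal K_M$.

*Proof.* Write $(-\Delta)^m(r^\lambda\Phi)=r^{\lambda-2m}\mathcal P(\lambda)\Phi$. On spherical harmonics of degree $n$, the operator $\mathcal P(\lambda)$ is multiplication by
$$\prod_{j=0}^{m-1}(n-\lambda+2j)(n+\lambda-2j+d-2).$$
At $\lambda=m-d/2+i$ this equals $\prod_j|n+d/2-m+2j+i|^2$, so the associated form is coercive on $W^{m,2}(S^{d-1})$.

Let $\mathcal V$ be the closure of $\bigcup_MW^{m,2}_0(\Sigma_M)$ in $W^{m,2}(S^{d-1})$, with the inner product given by $(1-\Delta_S)^m$. Its annihilator consists of the elements of $W^{-m,2}$ supported at $-e_d$. Thus $\mathcal V=W^{m,2}(S^{d-1})$ if $d=2m+1$, and $\mathcal V=\{\Phi:\Phi(-e_d)=0\}$ if $d=2m$.

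On $\mathcal V$, the form of $\mathcal P(\lambda)$ is represented by $I+T(\lambda)$, where $T(\lambda)$ is compact and polynomial in $\lambda$. By the analytic Fredholm theorem, $I+T(\lambda)$ is invertible off a discrete set.

It is not invertible at $\lambda_0$. If $d=2m+1$, then $\lambda_0=0$ and the constants lie in its kernel. If $d=2m$, then $\lambda_0=\frac12$, and we use
$$\phi_0(X)=\int_0^\infty\log\frac{|X+se_d|}{s}\,\frac{ds}{\sqrt s}.$$
This function is continuous and homogeneous of degree $\frac12$. Since $\log|X|$ is a multiple of the fundamental solution of $\Delta^m$, the restriction $\Phi_0$ of $\phi_0$ to the sphere satisfies $\mathcal P(\frac12)\Phi_0=c\,\delta_{-e_d}$ with $c\ne0$. By elliptic regularity, $\Phi_0\in W^{m,2}$. Moreover,
$$\Phi_0(-e_d)=2\int_0^\infty\log|1-v^{-2}|\,dv=0 .$$
So $\Phi_0\in\mathcal V$ is a nonzero element of the kernel.

Let $\pi_M$ be the orthogonal projection onto $W^{m,2}_0(\Sigma_M)$. As $M\to\infty$, $I+\pi_MT\pi_M\to I+T$ in norm, locally uniformly in $\lambda$. Take a small closed disc about $\lambda_0$ on whose boundary $I+T$ is invertible. Suppose that $I+\pi_MT\pi_M$ were invertible throughout the disc for arbitrarily large $M$. The maximum principle would bound the inverses at $\lambda_0$ uniformly, and $I+T(\lambda_0)$ would be invertible. So for large $M$ there is a nonzero kernel at some point of the disc. This kernel lies in the range of $\pi_M$ and provides $\Phi$. ∎

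### 7.2 The systems

Fix $\mathcal K=\mathcal K_M$. Our unknown $u$ takes values in the symmetric $k$-tensors on $\mathbb R^d$, complexified during the proof. Define
$$(\mathsf Cu)_{ij\alpha}=\partial_iu_{j\alpha}-\partial_ju_{i\alpha},$$
where $\alpha$ is a string of $k-1$ indices. For $\xi\ne0$, the kernel of the symbol $\mathsf C(\xi)$ is spanned by $\xi^{\otimes k}$. Indeed, a symmetric tensor in this kernel is annihilated by contraction with every vector orthogonal to $\xi$.

For $\varepsilon>0$ let
$$\mathcal L_\varepsilon=-\Delta+\varepsilon^{-1}\mathsf C^*\mathsf C .$$
Its energy density is $|\nabla u|^2+\varepsilon^{-1}|\mathsf Cu|^2$. So it is real and symmetric, and satisfies the Legendre condition. For $d=4,5$ we have $k=1$ and
$$-\mathcal L_\varepsilon=(1+2/\varepsilon)\Delta-(2/\varepsilon)\nabla\operatorname{div},$$
which is a Lamé operator of the kind stated in Theorem 4.

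Let $\mathcal H$ be the completion of the test fields on $\mathcal K$ in the norm $\|\nabla u\|_2$. Let $\mathcal H_0$ be the closure in $\mathcal H$ of $\{\nabla^k\zeta:\zeta\in C_c^\infty(\mathcal K)\}$. Then $\mathsf C=0$ on $\mathcal H_0$.

**Lemma 7.2.** $\operatorname{dist}(u,\mathcal H_0)\le C\|\mathsf Cu\|_2$ for all $u\in\mathcal H$.

*Proof.* We use Sobolev's integral representation. Let $\varrho$ be a smooth probability density on the sphere, supported in $\{\omega_d>M|\omega'|\}$. For a test field $u$ put
$$Pu(X)=\frac1{(k-1)!}\int_{S^{d-1}}\int_0^\infty r^{k-1}\,u(X-r\omega)\cdot\omega^{\otimes k}\,dr\,\varrho(\omega)\,d\omega .$$
Taylor's formula gives $P\nabla^k\zeta=\zeta$.

The convolution kernel of $P$ is smooth off the origin and homogeneous of degree $k-d$. Hence $\nabla^kP$ has a bounded Fourier symbol $\Pi(\xi)$, and this symbol fixes $\xi^{\otimes k}$. For every symmetric tensor $v$, therefore,
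$$|\xi|\,|v-\Pi(\xi)v|\lesssim|\xi|\operatorname{dist}(v,\mathbb C\xi^{\otimes k})\lesssim|\mathsf C(\xi)v| .$$
By Plancherel's theorem, $\|\nabla(u-\nabla^kPu)\|_2\lesssim\|\mathsf Cu\|_2$.

If $u$ is supported in $\mathcal K$, so is the smooth function $Pu$, by the choice of $\varrho$. Also $|\nabla^jPu|\lesssim|X|^{k-d-j}$ at infinity. Cutting off at large radii shows that $\nabla^kPu\in\mathcal H_0$. The lemma follows by density. ∎

Define a bounded self-adjoint operator $B$ on $\mathcal H$ by
$$\langle Bu,v\rangle_{\mathcal H}=\int\mathsf Cu\cdot\overline{\mathsf Cv}.$$
Then $B=0$ on $\mathcal H_0$. By Lemma 7.2, $B\ge2c$ on $\mathcal H_0^\perp$ for some $c>0$. Therefore
$$R(\varepsilon)=(I+\varepsilon^{-1}B)^{-1}=\varepsilon(\varepsilon+B)^{-1} \tag{7.1}$$
extends holomorphically to $|\varepsilon|<2c$, and $R(0)$ is the orthogonal projection onto $\mathcal H_0$.

### 7.3 Transferring the singularity

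It suffices to treat finite $p$. The hypothesis on $p$ says exactly that
$$\kappa_1:=\frac{d-2}2-\frac{d-1}p>\frac12 .$$
Since $\lambda_0-k+\frac{d-2}2=\frac12$, we can choose $M,\lambda,\phi$ in Lemma 7.1 so that
$$0<\kappa_0:=\operatorname{Re}\lambda-k+\frac{d-2}2<\kappa_1 .$$

Let $\chi$ be a radial cutoff equal to $1$ on the unit ball. Since $\kappa_0>0$, the field $w=\nabla^k(\chi\phi)$ has finite energy, and cutting off near the vertex shows that $w\in\mathcal H_0$. By elliptic regularity, $\Phi$ is smooth on $\overline{\Sigma_M}$. So $g=(-\Delta)^m(\chi\phi)$ is bounded in $\mathcal K$ and has bounded support. The same is true of
$$\psi(X)=\frac{e_d^{\otimes k}}{(k-1)!}\int_0^\infty r^{k-1}g(X+re_d)\,dr,\qquad X\in\mathcal K .$$
Integration by parts gives, for $\zeta\in C_c^\infty(\mathcal K)$,
$$\langle w,\nabla^k\zeta\rangle_{\mathcal H}=\int g\bar\zeta=\int\psi\cdot\nabla^k\bar\zeta. \tag{7.2}$$

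Let $v_\psi\in\mathcal H$ be the Riesz representative of $\psi$, and put $u_\varepsilon=R(\varepsilon)v_\psi$. For $\varepsilon>0$, this is the solution in $\mathcal H$ of $\mathcal L_\varepsilon u_\varepsilon=\psi$. By (7.2), $u_0=w$.

The field $\nabla^k\phi$ is not identically zero, since $\phi$ is nonzero and has zero Dirichlet data. Choose a test field $\beta$ supported in $\mathcal K\cap\{|X|<1\}$ with $\int\nabla^k\phi\cdot\beta=1$. Define
$$F_n(\varepsilon)=e^{-n(d-2)/2}\int u_\varepsilon(e^{-n}X)\cdot\beta(X)\,dX .$$
The dilations $u\mapsto r^{(d-2)/2}u(r\,\cdot)$ are unitary on $\mathcal H$. So by (7.1), the functions $F_n$ are holomorphic near the disc $|\varepsilon|\le c$ and uniformly bounded on it. By homogeneity, $|F_n(0)|=e^{-n\kappa_0}$.

We claim that
$$\limsup_{n\to\infty}\tfrac1n\log|F_n(\varepsilon)|>-\kappa_1\quad\text{for some }\varepsilon\in(0,c]. \tag{7.3}$$
Suppose not. For $0<r<c$, let $\omega_r$ be harmonic measure at $0$ in the slit disc $\{|\varepsilon|<c\}\setminus[r,c]$. By subharmonicity,
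$$-\kappa_0\le\int\tfrac1n\log|F_n|\,d\omega_r .$$
The integrands are uniformly bounded above. Their upper limit is at most $-\kappa_1$ on the slit and at most $0$ on the circle. Fatou's lemma gives $\kappa_0\ge\kappa_1\,\omega_r([r,c])$. As $r\to0$, we have $\omega_r([r,c])\to1$. Hence $\kappa_0\ge\kappa_1$, a contradiction. This proves (7.3).

Fix $\varepsilon$ as in (7.3). Let $F$ be the convolution of $1_{\mathcal K}\psi$ with the fundamental matrix of $\mathcal L_\varepsilon$. Then $F\in C^1(\mathbb R^d)$, and $u=F-u_\varepsilon$ solves $\mathcal L_\varepsilon u=0$ in $\mathcal K$.

Let $G=\mathcal K\cap\{|X|<R\}$, with $R$ so large that $\psi=0$ near $|X|=R$. This is a bounded Lipschitz domain. The field $u_\varepsilon$ has zero trace on $\partial\mathcal K$ and is smooth up to $\partial\mathcal K$ near $|X|=R$. Thus $u$ is an energy solution in $G$ with Lipschitz boundary values.

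If $Nu\in L^p(\partial G)$, then $|u|\lesssim\delta^{-(d-1)/p}$. Since $F$ is bounded on $G$, this gives $|F_n(\varepsilon)|\lesssim e^{-n\kappa_1}$, contrary to (7.3). Therefore $Nu\notin L^p$. The system is real, so the real or the imaginary part of $u$ is a real counterexample. ∎
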